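\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\MS}{\operatorname{SS}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Matsuki duality on arbitrary $G$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

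\begin{abstract}
Let $H$ and $H'$ be associated symmetric subgroups of a real reductive group $G$, for instance a symmetric subgroup $K$ and the corresponding real form $G^0$ of a complex group. On a flag manifold, Matsuki duality matches the orbits of $H$ with those of $H'$, and Mirkovi\'c, Uzawa and Vilonen lifted it to an equivalence of equivariant derived categories. We extend this equivalence to every manifold with an action of $G$, and we determine its exact domain. It holds precisely for the sheaves whose microsupport is sent by the moment map to elements with purely imaginary eigenvalues. No compactness, constructibility, or finiteness of the set of orbits is required. We deduce Matsuki dualities for spherical varieties, for character sheaves, and for moduli of bundles on a curve of any genus.
\end{abstract}

\keywords{Matsuki duality; symmetric pairs; real forms; equivariant sheaves; microsupport}
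\subjclass[2020]{22E46; 14L30; 32S60; 35A27}

\maketitle

\section{Introduction}
\label{S1}

The purpose of this paper is to extend Matsuki duality from flag varieties to all manifolds acted on by a reductive group. Let $G$ be a connected complex reductive group, $K$ a symmetric subgroup, and $G^0$ the corresponding real form. Matsuki \cite{M1,M2} found a bijection between the $K$-orbits and the $G^0$-orbits of $G/B$ which reverses the closure order. His theorem holds more generally for two associated symmetric subgroups of a real reductive group. Following a conjecture of Kashiwara, Mirkovi\'c, Uzawa and Vilonen \cite{MUV} showed that the bijection comes from an equivalence between the two equivariant derived categories, given by averaging.

The duality has since been carried over to several infinite-dimensional spaces. Fresse and Penkov \cite{FP} proved it for ind-varieties of maximal generalized flags. The affine Grassmannian is treated in \cite{N} for orbits and in \cite{CN2} for sheaves. Orbits on affine flag varieties are treated in \cite{CY}, where a version for sheaves is announced. There is also a monodromic version for torus bundles over $G/B$, see \cite{Chen,IY}. All these spaces are flag varieties or are built from them. Likewise, the axiomatic setting of \cite{MUV} requires the orbits of the two groups to be the stable and unstable manifolds of one gradient flow.

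One would like to know whether the duality is a property of flag varieties or of the pair of groups. For orbits, little can be expected in general. Already for $G=\mathrm{SL}_2(\CC)$ acting on $\mathbb{P}^1\times\mathbb{P}^1$, the generic orbits of $K=\CC^*$ depend on a complex parameter and those of $G^0=\mathrm{SU}(1,1)$ on a real one. The averaging functors, on the other hand, are defined on any $G$-space. We show that they always give a duality, and we find exactly which sheaves take part in it.

Let $G$ be a real reductive group with Cartan involution $\theta$, and let $\sigma$ be an involution commuting with $\theta$. Let $H\subset G^\sigma$ and $H'\subset G^{\sigma\theta}$ be associated symmetric subgroups, with common maximal compact subgroup $L$ (see Section \ref{S2.1}). Let $X$ be any manifold with a smooth action of $G$. We denote by $D_H(X)$ the bounded equivariant derived category of sheaves of modules over a commutative ring $\Bbbk$ of finite global dimension. Restricting the equivariance to $L$, and then averaging over $H'/L$ with compact supports or over $H/L$ with arbitrary supports, defines the \emph{Matsuki functors}
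\[
\Phi:D_H(X)\to D_{H'}(X),\qquad \Psi:D_{H'}(X)\to D_H(X).
\]
The functor $\Phi$ is left adjoint to $\Psi$.

Let $\mu:T^*X\to\fg^*\cong\fg$ be the moment map, and let $\cE\subset\fg$ be the closed cone of elements with purely imaginary eigenvalues. It contains the nilpotent cone $\cN$. We call a complex $F$ \emph{elliptic} if its microsupport satisfies $\mu(\MS(F))\subset\cE$. For $\Lambda\subset T^*X$, we write $D_H^\Lambda(X)\subset D_H(X)$ for the full subcategory of objects with microsupport in $\Lambda$.

\begin{theorem}
\label{T1}
Let $X$ be a $G$-manifold, $F\in D_H(X)$, and $F'\in D_{H'}(X)$.
\begin{itemize}
\item[\rm (a)] The complexes $\Phi F$ and $\Psi F'$ are elliptic.
\item[\rm (b)] The unit $F\to\Psi\Phi F$ is an isomorphism if and only if $F$ is elliptic. The counit $\Phi\Psi F'\to F'$ is an isomorphism if and only if $F'$ is elliptic.
\item[\rm (c)] For every closed, conic, $G$-stable subset $\Lambda\subset\mu^{-1}(\cE)$, the functors $\Phi$ and $\Psi$ are mutually inverse equivalences
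\[
D_H^\Lambda(X)\simeq D_{H'}^\Lambda(X).
\]
\item[\rm (d)] If $G$, $\sigma$, $X$ and the action are semialgebraic and $\Bbbk$ is a field, then these equivalences preserve semialgebraic constructibility.
\end{itemize}
\end{theorem}

On a flag manifold every complex is elliptic, so we obtain a new proof of the equivalence of \cite{MUV}. For $X=G$, the theorem describes the range of the Radon transform between the symmetric spaces $H\backslash G$ and $H'\backslash G$, and inverts the transform on elliptic complexes. Other choices of $X$ give dualities for spherical varieties, for character sheaves on groups and on symmetric spaces, and for moduli of $G$-bundles. These are stated in Section \ref{S5}.

The proof makes no use of the orbits in $X$. Part (a) is Proposition \ref{P3}. For part (b), we express the cones of the unit and the counit as cohomology with supports on an open subset of $H/L\times H'/L$. We map this subset properly to a half-plane, and show that ellipticity forces the direct image to propagate with speed at most one. This rests on an inequality for matrices with imaginary spectrum (Propositions \ref{P1} and \ref{P2}). The required vanishing follows from the bound on the speed (Propositions \ref{P4} and \ref{P5}). Parts (c) and (d) are then formal.

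Two lines of earlier work are related to the statement. For complex groups, sheaves with nilpotent microsupport are known to be governed by the flag variety, through the horocycle transform and the Hecke category \cite{MV,Gi,BGO,DF}. This suggests the case of Theorem \ref{T1}\,(c) where $G$ is complex and $\Lambda\subset\mu^{-1}(\cN)$, although we know of no reference for it. Our argument is of a different kind, and it applies to real groups and to the whole cone $\cE$. Secondly, the elements with real eigenvalues, which form the cone $i\cE$, appear in the homeomorphism between real and symmetric matrices constructed by Chen and Nadler in classical types \cite{CN1}.

\subsection*{Organization of the paper}
Section \ref{S2} fixes the notation and recalls what we need about microsupports and averaging. Section \ref{S3} contains the estimates on $\cE$ and involves no sheaves. Theorem \ref{T1} is proved in Section \ref{S4}, and its applications are collected in Section \ref{S5}.

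Manifolds are smooth, Hausdorff, second countable, and of finite dimension. Functors between categories of sheaves are derived unless we say otherwise. For a matrix $A$ we put $|A|^2=\sum_{i,j}|A_{ij}|^2$. The main symbols are listed after Section \ref{S5}.

\section{Notation and preliminary facts}
\label{S2}

\subsection{Reductive groups and associated subgroups}
\label{S2.1}

By a \emph{real reductive group} we mean a closed subgroup $G\subset\mathrm{GL}_n(\RR)$ which is stable under $\theta(g)={}^tg^{-1}$ and satisfies $G=U\exp\fp$. Here $U=G\cap\mathrm{O}_n(\RR)$, and $\fg=\fu\oplus\fp$ is the decomposition of the Lie algebra into skew-symmetric and symmetric matrices. Complex reductive groups and their real forms are of this kind.

Let $\sigma$ be an involutive automorphism of $G$ commuting with $\theta$. Write
\[
\fu=\fl\oplus\fm,\qquad \fp=\fp_1\oplus\fp_2,
\]
where $\sigma=1$ on $\fl$ and $\fp_1$, and $\sigma=-1$ on $\fm$ and $\fp_2$. This is a grading of $\fg$ by $(\mathbb{Z}/2)^2$. In particular
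\begin{equation}
\label{brackets}
[\fp_1,\fp_1]+[\fp_2,\fp_2]\subset\fl,\qquad [\fp_2,\fm]\subset\fp_1,\qquad [\fp_2,\fp_1]\subset\fm.
\end{equation}
Fix an open subgroup $L\subset U^\sigma$. The \emph{associated symmetric subgroups}
\[
H=L\exp\fp_1,\qquad H'=L\exp\fp_2
\]
are open in $G^\sigma$ and $G^{\sigma\theta}$ respectively. Replacing $\sigma$ by $\sigma\theta$ exchanges them. The table gives some examples.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|}
\hline
$G$ & $H$ & $H'$ \\
\hline
complex reductive & symmetric subgroup $K$ & real form $G^0$ \\
$\mathrm{GL}_{p+q}(\RR)$ & $\mathrm{GL}_p(\RR)\times\mathrm{GL}_q(\RR)$ & $\mathrm{O}(p,q)$ \\
$G_1\times G_1$ & $\{(g,g):g\in G_1\}$ & $\{(g,\theta g):g\in G_1\}$ \\
\hline
\end{tabular}
\end{center}

After replacing the embedding of $G$ by $g\mapsto\operatorname{diag}(g,\sigma g)$, we may assume that the form $\tr(AB)$ on $\fg$ is $\sigma$-invariant. The four summands of $\fg$ are then orthogonal. We use this form to identify $\fg^*$ with $\fg$ and $\fp_i^*$ with $\fp_i$. Thus $\fh^\perp=\fm\oplus\fp_2$.

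\begin{definition}
The \emph{elliptic cone} $\cE\subset\fg$ is the set of matrices all of whose eigenvalues lie in $i\RR$. Its elements need not be semisimple. We denote by $\cN\subset\cE$ the set of nilpotent matrices in $\fg$.
\end{definition}

Both sets are closed, and stable under $G$ and under real scalars. Proposition \ref{P1}\,(b) will show that $\cE$, as a subset of $\fg^*$, does not depend on the embedding.

For $w\in\fp$ we use the operators on $\fg$ given by the power series
\[
S_w=\frac{\sinh(\ad w)}{\ad w},\qquad C_w=\frac{\cosh(\ad w)-1}{\ad w}.
\]
The differential of the exponential map is
\begin{equation}
\label{dexp}
(de^w)\,e^{-w}=(S_w+C_w)\,dw.
\end{equation}
If $w\in\fp_i$, then $S_w\fp_i=\fp_i$ and $C_w\fp_i\subset\fl$. The operator $S_w$ is symmetric for the trace form, and $C_w$ is skew. Since $\ad w$ is self-adjoint for the Euclidean norm on matrices, we also have
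\begin{equation}
\label{expanding}
|S_wA|\geq|A|\quad\mbox{for all $A\in\fg$.}
\end{equation}

\subsection{Microsupport}
\label{S2.2}

Let $D(M)$ be the bounded derived category of sheaves of $\Bbbk$-modules on a manifold $M$. The microsupport $\MS(F)$ of $F\in D(M)$ is a closed conic subset of $T^*M$, see \cite[Chapter V]{KS}. We use four of its properties.

\begin{itemize}
\item[\rm (S1)] If $f:M'\to M$ is a submersion, then $\MS(f^*F)$ consists of the pull-backs of the covectors of $\MS(F)$ \cite[Proposition 5.4.5]{KS}.
\item[\rm (S2)] If $f:M\to M'$ is proper and $\zeta\in\MS(f_*F)$ is a covector at $x'$, then the pull-back of $\zeta$ at some point of $f^{-1}(x')$ lies in $\MS(F)$ \cite[Proposition 5.4.4]{KS}.
\item[\rm (S3)] Let $V$ be a finite-dimensional real vector space, $p:V\times M\to M$ the projection, and $F\in D(V\times M)$. If $\zeta\in\MS(p_*F)\cup\MS(p_!F)$, then there is a sequence $(v_k,\beta_k,\zeta_k)\in\MS(F)\subset V\times V^*\times T^*M$ with $\beta_k\to0$ and $\zeta_k\to\zeta$. This is due to Tamarkin, see \cite[Theorem 1.16]{GS}.
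\item[\rm (S4)] In $\RR^2$ with coordinates $(\rho,s)$, let $\gamma$ be one of the two cones $\{\pm s\geq|\rho|\}$. Let $O_0\subset O_1$ be open sets stable under translation by $\gamma$, such that $(x+\gamma)\setminus O_0$ is compact for all $x\in O_1$. Let $F\in D(\RR^2)$. Assume that, over a neighborhood of $O_1\setminus O_0$, every covector $a\,d\rho+b\,ds$ in $\MS(F)$ satisfies $|b|\leq|a|$. Then $\mathrm{R}\Gamma_{O_1\setminus O_0}(O_1;F)=0$. This is a special case of \cite[Proposition 5.2.1]{KS}.
\end{itemize}

\subsection{Equivariant sheaves and averaging}
\label{S2.3}

Let $X$ be a $G$-manifold. The moment map is the $G$-equivariant map $\mu:T^*X\to\fg^*$ given by
\[
\langle\mu(\zeta),A\rangle=\Big\langle\zeta,\frac{d}{dt}\Big|_{t=0}e^{tA}x\Big\rangle\qquad(\zeta\in T^*_xX,\ A\in\fg).
\]
We refer to \cite{BL} for equivariant derived categories. The microsupport of an equivariant complex is that of the underlying object of $D(X)$, and an equivariant complex is zero if its underlying object is zero. Applying (S1) to the action and to the projection $H\times X\to X$, we get
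\begin{equation}
\label{equivariance}
\mu(\MS(F))\subset\fh^\perp=\fm\oplus\fp_2\quad\mbox{for all $F\in D_H(X)$.}
\end{equation}

We recall the following facts from \cite[\S3.7]{BL} and \cite{MUV}. As $H/L$ is contractible, the restriction functor $D_H(X)\to D_L(X)$ is fully faithful, and we regard it as an inclusion. It has a right adjoint $\Av_*$ and a left adjoint $\Av_!$. The corresponding functors for $H'$ are denoted by $\Av'_*$ and $\Av'_!$. Consider the $L$-equivariant maps
\[
p_i,a_i:\fp_i\times X\to X,\qquad p_i(w,x)=x,\quad a_i(w,x)=e^wx\qquad(i=1,2).
\]
Each of them is a trivial fibration with fiber $\fp_i$. As endofunctors of $D_L(X)$,
\begin{equation}
\label{averaging}
\Av_*=p_{1*}a_1^*,\quad \Av_!=p_{1!}a_1^!,\quad \Av'_*=p_{2*}a_2^*,\quad \Av'_!=p_{2!}a_2^!.
\end{equation}
The adjunction morphisms are induced by the closed embeddings $\{0\}\times X\subset\fp_i\times X$. Hence, if $j$ denotes the open embedding defined by $w\neq0$, there are distinguished triangles
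\begin{equation}
\label{triangles}
\begin{gathered}
F\longrightarrow\Av'_!F\longrightarrow p_{2!}\,j_*j^*a_2^!F\stackrel{+1}{\longrightarrow},\\
p_{2*}\,j_!j^*a_2^*F\longrightarrow\Av'_*F\longrightarrow F\stackrel{+1}{\longrightarrow}.
\end{gathered}
\end{equation}

\begin{definition}
The functor $\Phi$ is the restriction of $\Av'_!$ to $D_H(X)$, and $\Psi$ is the restriction of $\Av_*$ to $D_{H'}(X)$.
\end{definition}

These functors are adjoint because $\mathrm{Hom}(\Phi F,F')$ and $\mathrm{Hom}(F,\Psi F')$ are both identified with $\mathrm{Hom}_{D_L(X)}(F,F')$.

\section{Estimates on the elliptic cone}
\label{S3}

We state two estimates, the second of which is the geometric form of the first. They are proved in Section \ref{S3.4}.

\subsection{Matrices with imaginary spectrum}
\label{S3.1}

If a matrix has imaginary spectrum, then its symmetric part is small or is far from commuting with its skew part. We need this in a form which allows the skew part to be arbitrarily large. Put $\delta=1/(8n^3)$.

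\begin{proposition}
\label{P1}
Let $m\in\fu$ and $y\in\fp$.
\begin{itemize}
\item[\rm (a)] If $m+y\in\cE$, then every real symmetric $n\times n$ matrix $w$ satisfies
\[
|y|^2\leq n\,|y|\,|y-w|+n^2\,|[m,w]|.
\]
\item[\rm (b)] We have $m+y\in\cE$ if and only if the closure of $\Ad(G)(m+y)$ meets $\fp^\perp=\fu$.
\item[\rm (c)] Assume that $m+y\in\cE$. Let $v\in\fp\setminus\{0\}$ and $c\in\RR\setminus\{0\}$ be such that $\big|y-c\,v/|v|\big|\leq\delta|c|$. Then
\[
|c|\sinh(\delta|v|)\leq4n^2\,|\sinh(\ad v)m|.
\]
\end{itemize}
\end{proposition}

\subsection{A map to the half-plane}
\label{S3.2}

Let $\Omega=\fp_1\times(\fp_2\setminus\{0\})$, and define $g:\Omega\to G$ by $g(u,v)=e^ve^u$. Every $\xi\in\fg^*$ gives a $1$-form
\[
\omega_\xi=\langle\xi,dg\cdot g^{-1}\rangle
\]
on $\Omega$. Let $\Sigma\subset T^*\Omega$ be the closure of the union of the graphs of the forms $\omega_\xi$ with $\xi\in\cE\cap\fh^\perp$.

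Let $P=\{(\rho,s)\in\RR^2:s<0\}$. We define $f:\Omega\to P$ by
\[
f(u,v)=\Big(\sqrt{1+|u|^2},\ \psi(|v|)\Big),\qquad\mbox{where}\quad\psi(r)=-\int_r^\infty\frac{4n^2\,dt}{\sinh(\delta t)}.
\]
The integral converges at $\infty$ and diverges at $0$. So $\psi$ is an increasing diffeomorphism from $(0,\infty)$ onto $(-\infty,0)$, and $f$ is smooth and proper.

\begin{proposition}
\label{P2}
Let $a,b\in\RR$. If the value of $f^*(a\,d\rho+b\,ds)$ at some point of $\Omega$ belongs to $\Sigma$, then $|b|\leq|a|$.
\end{proposition}

\subsection{Remarks}

\begin{remark}
For $w=y$, Proposition \ref{P1}\,(a) is, up to the constant, a case of Henrici's bound for the departure from normality \cite{He}, which also rests on Schur triangularization. That case only gives a lower bound for $|\sinh(\ad v)m|$ which is linear in $|v|$, and with such a bound the integral defining $\psi$ would diverge. The freedom in $w$ lets us merge nearby eigenvalues of $v/|v|$. This is what gives exponential growth uniformly near the walls of the Weyl chambers.
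\end{remark}

\begin{remark}
The coordinates $(u,v)$ are those of Mostow's decomposition $G=U\exp\fp_2\exp\fp_1$ \cite{Mo}. An exhaustion of $H'/L$ by balls is used by Schmid and Vilonen \cite{SV} to compute characteristic cycles on flag varieties. When $G=\mathrm{SL}_2(\RR)$ and $H$ is the diagonal subgroup, $G/H$ is the de Sitter surface and $\psi$ plays the role of conformal time. Propagation of sheaves on Lorentzian manifolds is studied in \cite{JS}. In general the metric of $G/H$ has arbitrary signature, and Proposition \ref{P2} replaces the causal structure.
\end{remark}

\subsection{Proofs}
\label{S3.4}

\begin{proof}[Proof of Proposition \ref{P1}]
(a) Choose an orthonormal basis of $\CC^n$ in which $m+y$ is upper triangular. In this basis $m$ is skew-Hermitian, and $y$ and $w$ are Hermitian. The diagonal of $m+y$ is imaginary, so $y_{ii}=0$. Moreover $m_{ij}=-y_{ij}$ for $i>j$, and therefore $m_{ij}=y_{ij}$ for $i<j$.

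Let $\Delta=\operatorname{diag}(-1,-2,\ldots,-n)$ and $A=[\Delta,m]$. Then $A_{ij}=(j-i)m_{ij}=|i-j|\,y_{ij}$. It follows that $|A|\leq n|y|$ and
\[
|y|^2\leq\sum_{i,j}|i-j|\,|y_{ij}|^2=\tr(Ay)=\tr\big(A(y-w)\big)+\tr\big(\Delta[m,w]\big).
\]
We conclude by the Cauchy--Schwarz inequality, since $|\Delta|\leq n^2$.

(b) The characteristic polynomial is constant on an orbit closure, and $\fu\subset\cE$. This gives one implication. Conversely, let $m+y\in\cE$, and let $\xi_0=m_0+y_0$ be an element of minimal norm in the closure of its orbit. Then $\xi_0\in\cE$. For all $z\in\fp$ we have
\[
0=\frac{d}{dt}\Big|_{t=0}|\Ad(e^{tz})\xi_0|^2=2\tr\big(z[\xi_0,{}^t\xi_0]\big)=4\tr\big(z[m_0,y_0]\big).
\]
As $[m_0,y_0]\in\fp$, this bracket vanishes. Part (a) with $w=y_0$ gives $y_0=0$.

(c) Dividing $m$ and $y$ by $c$, we may assume that $c=1$. Choose an orthonormal basis of $\RR^n$ in which $v/|v|=\operatorname{diag}(\lambda_1,\ldots,\lambda_n)$ with $\lambda_1\leq\ldots\leq\lambda_n$. Cut this list into blocks at each place where $\lambda_{i+1}-\lambda_i>\delta$. Let $w_i$ be the smallest member of the block of $\lambda_i$, and let $w=\operatorname{diag}(w_1,\ldots,w_n)$. Then $0\leq\lambda_i-w_i\leq n\delta$, so that
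\[
|y-w|\leq\delta+n^2\delta\leq\frac1{4n}.
\]
Also $|y|\geq1-\delta\geq\frac78$. By (a),
\begin{equation}
\label{lower}
n^2\,|[m,w]|\geq|y|\Big(|y|-\frac14\Big)>\frac12.
\end{equation}

The entries of $[m,w]$ are $(w_j-w_i)m_{ij}$, and those of $\sinh(\ad v)m$ are $\sinh\big(|v|(\lambda_i-\lambda_j)\big)m_{ij}$. We have $|w_i-w_j|\leq2$, and $w_i=w_j$ unless $|\lambda_i-\lambda_j|>\delta$. Comparing entries, we obtain
\[
\sinh(\delta|v|)\,|[m,w]|\leq2\,|\sinh(\ad v)m|.
\]
Together with (\ref{lower}) this proves (c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
We first compute $\omega_\xi$ for $\xi=m+y\in\fm\oplus\fp_2$. By (\ref{dexp}),
\[
dg\cdot g^{-1}=(S_v+C_v)\,dv+\Ad(e^v)(S_u+C_u)\,du.
\]
By (\ref{brackets}), the components of $\Ad(e^{-v})\xi$ in $\fp_1$ and in $\fl$ are $-\sinh(\ad v)m$ and $-\sinh(\ad v)y$. Hence $\omega_\xi(u,v)=(\alpha,\beta)\in\fp_1\times\fp_2$, where
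\begin{equation}
\label{components}
\alpha=-S_u\sinh(\ad v)m+C_u\sinh(\ad v)y,\qquad\beta=S_vy.
\end{equation}

Now let $(u,v)$ be a point as in the statement. We may assume that $b\neq0$. The value of $f^*(a\,d\rho+b\,ds)$ at $(u,v)$ is the pair
\[
\alpha=\frac{a\,u}{\sqrt{1+|u|^2}},\qquad\beta=c\,\frac{v}{|v|},\qquad\mbox{where}\quad c=\frac{4n^2\,b}{\sinh(\delta|v|)}.
\]
By assumption there are points $(u_k,v_k)\to(u,v)$ and elements $\xi_k=m_k+y_k\in\cE\cap\fh^\perp$ such that $\omega_{\xi_k}(u_k,v_k)\to(\alpha,\beta)$. The sequence $(m_k)$ may be unbounded.

Since $S_v$ is invertible and $S_vv=v$, the second formula in (\ref{components}) shows that $y_k\to c\,v/|v|$. In particular $\sinh(\ad v_k)y_k\to0$. The first formula then gives
\[
\sinh(\ad v_k)m_k\longrightarrow-S_u^{-1}\alpha,
\]
and $|S_u^{-1}\alpha|\leq|\alpha|\leq|a|$ by (\ref{expanding}). For large $k$, Proposition \ref{P1}\,(c) applies to $m_k$, $y_k$, $v_k$ and $c$. In the limit we get
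\[
4n^2|b|=|c|\sinh(\delta|v|)\leq4n^2|a|.\qedhere
\]
\end{proof}

\section{Duality on an arbitrary $G$-manifold}
\label{S4}

We fix a $G$-manifold $X$. Theorem \ref{T1} will follow from the three propositions below, which are proved in Section \ref{S4.3}.

\subsection{The microsupport of an average}
\label{S4.1}

\begin{proposition}
\label{P3}
For every $F\in D_H(X)$ we have
\[
\MS(\Av'_!F)\cup\MS(\Av'_*F)\subset\mu^{-1}(\cE)\cap\overline{G\cdot\MS(F)}.
\]
\end{proposition}

\subsection{Double averages}
\label{S4.2}

We consider two families of closed subsets of $\Omega$:
\begin{itemize}
\item $Z\in\cZ_1$ if $|v|$ is bounded on $\{(u,v)\in Z:|u|\leq R\}$ for every $R$;
\item $Z\in\cZ_2$ if $|u|$ and $1/|v|$ are bounded on $Z$.
\end{itemize}
Both are stable under finite unions.

\begin{proposition}
\label{P4}
Let $E\in D(\Omega)$ be such that $\MS(E)\subset\Sigma$. Then
\[
\varinjlim_{Z\in\cZ_i}\mathrm{H}^\ell_Z(\Omega;E)=0\quad\mbox{for $i=1,2$ and all $\ell\in\mathbb{Z}$.}
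\]
\end{proposition}

\begin{proposition}
\label{P5}
Let $F\in D_H(X)$ be elliptic. Then the morphisms $F\to\Av'_!F$ and $\Av'_*F\to F$ induce isomorphisms
\[
\Av_*F\stackrel{\sim}{\longrightarrow}\Av_*\Av'_!F\qquad\mbox{and}\qquad\Av_!\Av'_*F\stackrel{\sim}{\longrightarrow}\Av_!F.
\]
\end{proposition}

\subsection{Proofs}
\label{S4.3}

\begin{proof}[Proof of Proposition \ref{P3}]
Up to a shift, the two underlying complexes are $p_{2!}a_2^*F$ and $p_{2*}a_2^*F$. Let $\zeta$ belong to the microsupport of one of them. By (S3) there is a sequence $(v_k,\beta_k,\zeta_k)\in\MS(a_2^*F)$ with $\beta_k\to0$ and $\zeta_k\to\zeta$. By (S1), the covector $e^{v_k}\cdot\zeta_k$ lies in $\MS(F)$, and $(v_k,\beta_k,\zeta_k)$ is its pull-back by $a_2$. This already shows that $\zeta\in\overline{G\cdot\MS(F)}$.

By (\ref{equivariance}) we can write $\mu(e^{v_k}\cdot\zeta_k)=m_k+y_k\in\fm\oplus\fp_2$. Formula (\ref{dexp}) gives $\beta_k=S_{v_k}y_k$, so $y_k\to0$ by (\ref{expanding}). Since $m_k$ is skew-symmetric, every eigenvalue $\lambda$ of $m_k+y_k$ satisfies $|\operatorname{Re}\lambda|\leq|y_k|$. The matrix $\mu(\zeta_k)$ is conjugate to $m_k+y_k$ and tends to $\mu(\zeta)$. By continuity of eigenvalues, $\mu(\zeta)\in\cE$.
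\end{proof}

\begin{proof}[Proof of Proposition \ref{P4}]
Let $E'\in D(\RR^2)$ be the extension by zero of $f_*E\in D(P)$. By (S2) and Proposition \ref{P2}, every covector $a\,d\rho+b\,ds$ of $\MS(E')$ over $P$ satisfies $|b|\leq|a|$. For a closed subset $T\subset P$ we have
\[
\mathrm{R}\Gamma_{f^{-1}(T)}(\Omega;E)=\mathrm{R}\Gamma_T(P;E').
\]
Given $Z\in\cZ_i$, it is therefore enough to find such a set $T$ with $Z\subset f^{-1}(T)\in\cZ_i$ and $\mathrm{R}\Gamma_T(P;E')=0$. Put $\gamma=\{s\geq|\rho|\}$.

\smallskip
\noindent
{\it Case 1: $Z\in\cZ_1$.}

The map $f:Z\to\RR^2$ is proper. Indeed, on the preimage of a bounded set, $|u|$ and $1/|v|$ are bounded, and then $|v|$ is bounded because $Z\in\cZ_1$. So $f(Z)$ is closed in $\RR^2$.

Let $T=f(Z)-\gamma\subset P$. This set is also closed in $\RR^2$: if $z_k-c_k$ converges, with $z_k\in f(Z)$ and $c_k\in\gamma$, then the $s$-coordinates of the $c_k$ are bounded above, so $(c_k)$ is bounded. In particular $T$ has no accumulation point on the line $s=0$, and hence $f^{-1}(T)\in\cZ_1$.

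The open set $O_0=\RR^2\setminus T$ is stable under translation by $\gamma$, and $(x+\gamma)\cap T$ is compact for all $x\in\RR^2$. By (S4) with $O_1=\RR^2$, we get $\mathrm{R}\Gamma_T(P;E')=\mathrm{R}\Gamma_T(\RR^2;E')=0$.

\smallskip
\noindent
{\it Case 2: $Z\in\cZ_2$.}

Here $f(Z)$ is bounded, so for large $N$ it is contained in the triangle
\[
T=P\cap\big((0,-N)+\gamma\big).
\]
We have $f^{-1}(T)\in\cZ_2$. The open sets $O_1=P$ and $O_0=P\setminus T$ are stable under translation by $-\gamma$. For $x\in P$, the set $(x-\gamma)\setminus O_0=(x-\gamma)\cap((0,-N)+\gamma)$ is compact. By (S4) for the cone $-\gamma$, we get $\mathrm{R}\Gamma_T(P;E')=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P5}]
Consider the maps
\[
\Omega\times X\stackrel{j}{\longrightarrow}\fp_1\times\fp_2\times X\stackrel{q}{\longrightarrow}\fp_1\times X\stackrel{p_1}{\longrightarrow}X,
\]
where $j$ is the inclusion and $q$ is the projection. Let $\tilde F\in D(\Omega\times X)$ be the inverse image of $F$ by the submersion $(u,v,x)\mapsto e^ve^ux$.

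We apply $\Av_*$ to the first triangle of (\ref{triangles}) and $\Av_!$ to the second, and we forget the equivariance. Since $a_i$ is a trivial fibration with fiber $\fp_i$, the functor $a_i^!$ is a shift of $a_i^*$, and base change by $a_1$ commutes with both kinds of direct image. Up to shifts, the cones of the two morphisms in the statement are thus
\[
Q_1=p_{1*}\,q_!\,j_*\tilde F\qquad\mbox{and}\qquad Q_2=p_{1!}\,q_*\,j_!\tilde F.
\]
We must show that $Q_1=Q_2=0$.

For an open subset $W\subset X$ diffeomorphic to a vector space, let $E_W\in D(\Omega)$ be the direct image (with arbitrary supports) of $\tilde F|_{\Omega\times W}$ by the projection to $\Omega$.

\medskip
\noindent
{\it Claim 1:} $\MS(E_W)\subset\Sigma$.

\medskip
\noindent
{\it Claim 2:} For $x\in X$, $i=1,2$ and $\ell\in\mathbb{Z}$, we have
\[
\mathcal{H}^\ell(Q_i)_x=\varinjlim_{W\ni x}\ \varinjlim_{Z\in\cZ_i}\mathrm{H}^\ell_Z(\Omega;E_W).
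\]

The two claims and Proposition \ref{P4} show that all stalks of $Q_1$ and $Q_2$ vanish.

\medskip
\noindent
{\it Proof of Claim 1.}
By (S1), the component along $\Omega$ of a covector of $\MS(\tilde F)$ has the form $\omega_\xi(u,v)$ with $\xi\in\mu(\MS(F))$. As $F$ is elliptic, (\ref{equivariance}) gives $\xi\in\cE\cap\fh^\perp$. Hence $\MS(\tilde F)\subset\Sigma\times T^*X$. Since $\Sigma$ is closed, the claim follows from (S3).

\medskip
\noindent
{\it Proof of Claim 2.}
Let $I$ be an injective resolution of $\tilde F$. On a manifold, soft and c-soft sheaves are the same. They are acyclic for both kinds of direct image, and both kinds of direct image preserve them (see \cite[\S2.5]{KS}). So $Q_1$ and $Q_2$ are computed by applying the underived functors to $I$. A section of the resulting complex over $W$ is a section $t$ of $I$ over $\Omega\times W$ satisfying the following condition:
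\begin{itemize}
\item for $Q_1$, the closure of $\operatorname{supp}t$ in $\fp_1\times\fp_2\times W$ is proper over $\fp_1\times W$;
\item for $Q_2$, the set $\operatorname{supp}t$ is closed in $\fp_1\times\fp_2\times W$, and the closure of its image in $\fp_1\times W$ is proper over $W$.
\end{itemize}
If $\operatorname{supp}t\subset Z\times W$ with $Z\in\cZ_i$, then the condition for $Q_i$ holds.

Conversely, assume that $t$ satisfies the condition for $Q_i$. Let $W'$ be a neighborhood of $x$ with compact closure $\overline{W'}\subset W$, and let $Z$ be the projection to $\Omega$ of $(\operatorname{supp}t)\cap(\Omega\times\overline{W'})$. It is closed in $\Omega$. If $i=1$, properness gives $Z\in\cZ_1$. If $i=2$, then $|u|$ is bounded on $Z$, and $Z$ is closed in $\fp_1\times\fp_2$ and disjoint from $\{v=0\}$. So $1/|v|$ is bounded on $Z$, and $Z\in\cZ_2$. In both cases the restriction of $t$ to $\Omega\times W'$ is supported in $Z\times W'$.

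Consequently the stalk of $Q_i$ at $x$ is the complex
\[
\varinjlim_{W\ni x}\ \varinjlim_{Z\in\cZ_i}\Gamma_{Z\times W}(\Omega\times W;I).
\]
Each term computes $\mathrm{R}\Gamma_Z(\Omega;E_W)$, and filtered colimits are exact. This proves Claim 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Replacing $\sigma$ by $\sigma\theta$, we see that Propositions \ref{P3} and \ref{P5} remain true when $H$ and $H'$ are exchanged. Proposition \ref{P3} then gives (a). It also gives the ``only if'' statements in (b), because $\Psi\Phi F$ and $\Phi\Psi F'$ are always elliptic.

Let $\eta:\mathrm{id}\to\Av'_!$ and $\varepsilon:\Av_*\to\mathrm{id}$ be the adjunction morphisms on $D_L(X)$. By full faithfulness, $\varepsilon_F$ is invertible for $F\in D_H(X)$, and $\eta_{F'}$ is invertible for $F'\in D_{H'}(X)$. The unit $F\to\Psi\Phi F$ is the unique morphism whose composite with $\varepsilon_{\Phi F}$ is $\eta_F$. By naturality of $\varepsilon$, it equals $\Av_*(\eta_F)\circ\varepsilon_F^{-1}$. In the same way the counit equals $\eta_{F'}^{-1}\circ\Av'_!(\varepsilon_{F'})$. If $F$ is elliptic, then $\Av_*(\eta_F)$ is the first isomorphism of Proposition \ref{P5}. If $F'$ is elliptic, then $\Av'_!(\varepsilon_{F'})$ is the second one, with $H$ and $H'$ exchanged. This proves (b).

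By Proposition \ref{P3}, both $\Phi$ and $\Psi$ preserve the condition $\MS\subset\Lambda$. So (c) follows from (b).

For (d), replace $\fp_1$ and $\fp_2$ in (\ref{averaging}) by the diffeomorphic manifolds $\exp\fp_1$ and $\exp\fp_2$. These are the sets of positive definite symmetric matrices in $G^\sigma$ and $G^{\sigma\theta}$, so they are semialgebraic, and so are the maps $p_i$ and $a_i$. Direct and inverse images by semialgebraic maps preserve semialgebraic constructibility (see \cite{Sch}).
\end{proof}

\begin{remark}
\label{R-extra}
Let $J$ be another real reductive group acting on $X$, with an action commuting with that of $G$. Formulas (\ref{averaging}) define adjoint functors between $D_{H\times J}(X)$ and $D_{H'\times J}(X)$. Microsupports and isomorphisms are detected on underlying complexes. Hence Theorem \ref{T1}\,(a)--(c) holds for these categories as well, with $\mu$ still the moment map of $G$.
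\end{remark}

\section{Corollaries}
\label{S5}

The first consequence is that the double averages are projectors onto elliptic complexes.

\begin{corollary}
\label{C1}
The inclusion of the subcategory of elliptic complexes in $D_H(X)$ has left adjoint $\Av_*\Av'_!$ and right adjoint $\Av_!\Av'_*$. The essential image of $\Phi$ consists of all elliptic objects of $D_{H'}(X)$. If $F\in D_H(X)$ is elliptic, then
\[
\overline{G\cdot\MS(\Phi F)}=\overline{G\cdot\MS(F)}.
\]
\end{corollary}

\begin{proof}
Let $F,F_1\in D_H(X)$ with $F_1$ elliptic. Then $F_1\cong\Psi\Phi F_1$, and $\Psi$ is fully faithful on the elliptic complexes $\Phi F$ and $\Phi F_1$. Hence
\[
\mathrm{Hom}(F,F_1)=\mathrm{Hom}(\Phi F,\Phi F_1)=\mathrm{Hom}(\Psi\Phi F,F_1).
\]
The right adjoint is obtained by the dual argument, from the theorem with $H$ and $H'$ exchanged. The other assertions follow from Theorem \ref{T1}\,(a)--(b) and Proposition \ref{P3}.
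\end{proof}

On a complex flag variety, Schmid and Vilonen \cite{SV} relate the characteristic cycles of dual sheaves by the Kostant--Sekiguchi correspondence. We do not prove such a refinement of the last equality.

\begin{example}
For $X=G$, the functor $\Phi$ is the Radon transform of the double fibration
\[
H\backslash G\longleftarrow L\backslash G\longrightarrow H'\backslash G.
\]
Let $G=\mathrm{SL}_2(\RR)$ and let $H$ be the diagonal subgroup. Call a curve in the hyperboloid $H\backslash G$ timelike if its tangent vectors are hyperbolic elements of $\fg$. Its nonzero conormal vectors then have nonzero imaginary eigenvalues. So the constant sheaf on any properly embedded timelike curve can be recovered from its Radon transform, although its microsupport is not nilpotent.
\end{example}

Next we recover the case of flag manifolds. Let $G=UAN$ be an Iwasawa decomposition.

\begin{corollary}
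\label{C2}
Assume that the stabilizer of every point of $X$ contains a conjugate of $AN$. Then $\Phi:D_H(X)\to D_{H'}(X)$ is an equivalence.
\end{corollary}

\begin{proof}
The image of $\mu$ lies in $\Ad(G)(\mathfrak{a}+\mathfrak{n})^\perp$. We have $(\mathfrak{a}+\mathfrak{n})^\perp=\mathfrak{z}+\mathfrak{n}$, where $\mathfrak{z}$ is the centralizer of $\mathfrak{a}$ in $\fu$. Conjugation by $A$ contracts $\mathfrak{z}+\mathfrak{n}$ to $\mathfrak{z}$, so $\mathfrak{z}+\mathfrak{n}\subset\cE$. Thus every complex on $X$ is elliptic.
\end{proof}

For complex varieties, the elliptic cone reduces to the nilpotent cone. We identify the real and holomorphic cotangent bundles by taking real parts.

\begin{corollary}
\label{C3}
Let $G$ be a connected complex reductive group, $K$ a symmetric subgroup, and $G^0$ the corresponding real form. Let $X$ be a smooth quasi-projective $G$-variety, and let $\Bbbk$ be a field.
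\begin{itemize}
\item[\rm (a)] For an algebraically constructible $F\in D_K(X)$, the unit $F\to\Psi\Phi F$ is an isomorphism if and only if $\mu(\MS(F))\subset\cN$.
\item[\rm (b)] Assume that $X$ is spherical, and let $\Lambda=\mu^{-1}(\cN)$. Then $\Phi$ is an equivalence from the algebraically constructible objects of $D_K^\Lambda(X)$ onto the semialgebraically constructible objects of $D_{G^0}^\Lambda(X)$.
\end{itemize}
\end{corollary}

\begin{proof}
(a) The set $\mu(\MS(F))$ is stable under $\CC^*$, and $\cE\cap i\cE=\cN$. So this is Theorem \ref{T1}\,(b).

(b) By Theorem \ref{T1}\,(c)--(d), we only have to show that a semialgebraically constructible object of $D_K^\Lambda(X)$ is algebraically constructible. Its microsupport lies in the closed conic algebraic subset $\Lambda_K=\mu^{-1}(\cN\cap\mathfrak{k}^\perp)$. It suffices to prove that $\Lambda_K$ is isotropic. Indeed, $\Lambda_K$ is then contained in the union of the conormal bundles of an algebraic Whitney stratification, and the cohomology sheaves are locally constant on the strata \cite[\S\S8.3--8.5]{KS}.

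Let $\mathcal{B}$ be the flag variety of $G$. There are finitely many $K$-orbits $\mathcal{O}\subset\mathcal{B}$, and, as $X$ is spherical, finitely many $G$-orbits $\mathbb{O}\subset\mathcal{B}\times X$. Each intersection $\mathbb{O}\cap(\mathcal{O}\times X)$ is smooth, because $\mathbb{O}\to\mathcal{B}$ is a submersion. Let $\zeta\in\Lambda_K$. Since $\mu(\zeta)$ is nilpotent, it is the moment of some covector $\nu\in T^*\mathcal{B}$. Then $\nu$ is conormal to an orbit $\mathcal{O}$, and $(-\nu,\zeta)$ is conormal to an orbit $\mathbb{O}$. Hence $(0,\zeta)$ is conormal to $\mathbb{O}\cap(\mathcal{O}\times X)$.

Thus $\Lambda_K$ lies in the projection to $T^*X$ of the intersection of finitely many conormal bundles with $\mathcal{B}\times T^*X$. On this intersection the canonical $1$-form vanishes, and it is the pull-back of the canonical $1$-form of $T^*X$. By generic smoothness, the latter vanishes on $\Lambda_K$.
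\end{proof}

\begin{example}
Let $G=\mathrm{SL}_2(\CC)$, $K=\CC^*$ and $X=\mathbb{P}^1\times\mathbb{P}^1$. For $c\in\CC^*$, consider the $K$-stable curve $z_2=cz_1$. The moment of its conormal vector $dz_1/z_1-dz_2/z_2$ takes the values $(1-c^{-1})/z_1$, $0$ and $(1-c)z_1$ on the vector fields $\partial_z$, $z\partial_z$ and $z^2\partial_z$. It is nilpotent only for $c=1$. So the duality holds for the constant sheaf on the diagonal and fails for all other curves of the family.
\end{example}

We now take $X=G$, with $T^*G=G\times\fg^*$. Let $\Lambda$ be either $G\times\cE$ or $G\times\cN$. For an automorphism $\tau$ of $G$, let $G_\tau$ denote the group $G$ acting on itself by $g\cdot x=gx\tau(g)^{-1}$.

\begin{corollary}
\label{C4}
Let $G$ be a real reductive group.
\begin{itemize}
\item[\rm (a)] For any two pairs $(H_1,H_1')$ and $(H_2,H_2')$ of associated symmetric subgroups, acting by left and right translations, we have
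\[
D^\Lambda_{H_1\times H_2}(G)\simeq D^\Lambda_{H_1'\times H_2}(G)\simeq D^\Lambda_{H_1'\times H_2'}(G).
\]
\item[\rm (b)] If $\tau$ commutes with $\theta$, then $D^\Lambda_{G_\tau}(G)\simeq D^\Lambda_{G_{\tau\theta}}(G)$.
\end{itemize}
\end{corollary}

\begin{proof}
The moments of a covector for the left and right actions are conjugate up to sign. Part (a) follows by using Remark \ref{R-extra} on each side in turn. For (b), apply Theorem \ref{T1} to $G\times G$ and to the involution $(g,h)\mapsto(\tau^{-1}h,\tau g)$. The associated subgroups are the graphs of $\tau$ and $\tau\theta$.
\end{proof}

Suppose that $G$ is connected and complex, $\Bbbk=\CC$, and $\Lambda=G\times\cN$. Then $D^\Lambda_{K\times K}(G)$ contains the character sheaves of the symmetric space $G/K$ \cite{Gi,Gr}, and part (a) realizes them on $G^0\backslash G/K$ and on $G^0\backslash G/G^0$. The simple perverse sheaves in $D^\Lambda_{G_{\mathrm{id}}}(G)$ are Lusztig's character sheaves, with arbitrary monodromy \cite{MV,Gi}. Part (b) transfers them to conjugation twisted by an antiholomorphic involution, which is an analogue of Shintani descent for the extension $\CC/\RR$. For $G=\mathrm{GL}_n(\RR)$, part (b) is a duality between similarity $x\mapsto gxg^{-1}$ and congruence $x\mapsto gx\,{}^tg$ of invertible matrices.

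Finally, let $G$ be a connected complex reductive group, and let $C$ be a smooth projective complex curve with distinct points $x_1,\ldots,x_r$. For each $i$, choose a symmetric subgroup $K_i$ with corresponding real form $G_i^0$. Let $\mathcal{Y}\to\mathrm{Bun}_G(C)$ be the $G^r$-torsor of trivializations at the points $x_i$. A covector on $\mathcal{Y}$ is a Higgs field with at most simple poles at these points. Let $\Lambda$ be the cone of nilpotent Higgs fields. Sheaves on stacks are taken in the analytic topology and are locally bounded, and their microsupport is defined on smooth charts.

\begin{corollary}
\label{C5}
In every genus, the Matsuki functors give an equivalence
\[
D^\Lambda_{K_1\times\cdots\times K_r}(\mathcal{Y})\simeq D^\Lambda_{G^0_1\times\cdots\times G^0_r}(\mathcal{Y}).
\]
In other words, symmetric and real level structures on $G$-bundles give the same category of sheaves with nilpotent microsupport.
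\end{corollary}

\begin{proof}
Let $T\to\mathrm{Bun}_G(C)$ be a smooth morphism from an affine variety. Then $Y=T\times_{\mathrm{Bun}_G(C)}\mathcal{Y}$ is a $G^r$-manifold, and these charts cover $\mathcal{Y}$. The moment map of $\mathcal{Y}$ is given by the residues, and the residues of a nilpotent Higgs field are nilpotent. So the pull-back of $\Lambda$ is a closed, conic, $G^r$-stable subset of $\mu^{-1}(\cN)\subset T^*Y$. The functors (\ref{averaging}) and their adjunction morphisms commute with inverse image to $Y$. Both the condition on microsupports and the invertibility of the unit and counit can be checked on these charts, where Theorem \ref{T1}\,(c) applies.
\end{proof}

\section*{Index of notation}

\begin{itemize}
\item[\S\ref{S1}:] $\Bbbk$, $D_H(X)$, $D_H^\Lambda(X)$, $|A|$
\item[\S\ref{S2.1}:] $\theta$, $\sigma$, $U$, $L$, $H$, $H'$, $\fl$, $\fm$, $\fp_1$, $\fp_2$, $\cE$, $\cN$, $S_w$, $C_w$
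\item[\S\ref{S2.2}:] $D(M)$, $\MS(F)$
\item[\S\ref{S2.3}:] $\mu$, $p_i$, $a_i$, $\Av_*$, $\Av_!$, $\Av'_*$, $\Av'_!$, $\Phi$, $\Psi$
\item[\S\ref{S3.1}:] $\delta$
\item[\S\ref{S3.2}:] $\Omega$, $\omega_\xi$, $\Sigma$, $P$, $f$, $\psi$
\item[\S\ref{S4.2}:] $\cZ_1$, $\cZ_2$
\end{itemize}

\end{document}
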